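\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\wid}{\mathbf{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}

\begin{document}

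\title{Existence of capillary hypersurfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact Riemannian manifold with boundary, of dimension $n+1\ge3$, contains an almost embedded hypersurface with any prescribed smooth mean curvature and any prescribed smooth contact angle that is everywhere acute or everywhere obtuse. The hypersurface is smooth when $n\le 4$. In general its singular set has dimension at most $n-7$ in the interior and at most $n-5$ on the boundary. For angles other than $\pi/2$, min-max existence was previously known only for $n=2$, with constant data and under a genericity or convexity assumption. The proof needs neither the gluing of replacements nor unique continuation. We approximate the min-max limit itself by critical points of penalized energies, whose boundary regularity follows from the $\eps$-regularity theory of De Masi--Edelen--Gasparetto--Li.
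\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A capillary hypersurface is a hypersurface whose mean curvature and whose angle of contact with the wall of a container are both prescribed. This paper asks whether one always exists. Let $(M^{n+1},g)$, $n\ge2$, be a smooth, compact, connected Riemannian manifold with boundary, and let $h\colon M\to\R$ and $\beta\colon\del M\to(0,\pi)$ be smooth. The Gauss free energy of a set of finite perimeter $E\subset M$ is
\begin{equation}\label{eq:energy}
\cA(E)=\cH^n(\del^*E\cap\mathring M)+\int_{\del^*E\cap\del M}\cos\beta\,d\cH^n-\int_Eh\,d\cH^{n+1}.
\end{equation}
If $E$ is a smooth critical point, with interface $\Sigma$ and outer normal $\nu$, and $N$ is the outer normal of $\del M$, then
\begin{equation}\label{eq:EL}
H:=\dive_\Sigma\nu=h\quad\text{on }\Sigma,\qquad g(\nu,N)=\cos\beta\quad\text{on }\del\Sigma.
\end{equation}
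Often the only local minimizers of $\cA$ are $\emptyset$ and $M$, so one looks for a mountain pass between them.

For closed manifolds this was carried out by Almgren, Pitts \cite{Pitts} and Schoen--Simon \cite{SS} when $h=0$, and by Zhou--Zhu \cite{ZZ1,ZZ2} for constant or generic $h$ and $n\le6$. Bellettini--Wickramasekera \cite{BW} treated $h\ge0$. The free boundary case $\beta\equiv\pi/2$, $h=0$ is due to Li--Zhou \cite{LZ} for $n\le6$, and to Bellettini--Li--Parise--Sarnataro \cite{BLPS} for all $n$.

For other angles, min-max existence has been established only for surfaces. Li--Zhou--Zhu \cite{LZZ} proved it in $3$-manifolds, for constant $h$ and $\beta$, and for an open dense set of metrics. De Masi--De Philippis \cite{DD} proved it for $h=0$ in convex domains of $\R^3$. The problem in higher dimensions is raised in \cite{LZZ}. Recently Wang--Zhang \cite{WZ} developed a compactness theory for stable capillary minimal hypersurfaces with constant angle in a Euclidean half-space. They remark that it provides the foundation for extending \cite{LZZ,DD} to ambient dimension $5$.

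We solve the problem in all dimensions, for all metrics, and for variable $h$ and $\beta$. As in \cite{ZZ1,LZZ}, solutions are allowed to touch themselves and the wall.

\begin{definition}\label{def:cap}
Let $U\subset M$ be relatively open. A relatively closed set $Z\subset U$ is \emph{negligible} if $\cH^{n-2}(Z)=0$ when $n\ge3$, or if $Z$ is locally finite when $n=2$.

An \emph{almost embedded capillary hypersurface} in $U$ is a smooth $n$-manifold $\Sigma$ with possibly empty boundary, properly immersed in $U\setminus Z$ for some negligible $Z$, together with a unit normal $\nu$. We require that $\del\Sigma$ is mapped into $\del M$ and that \eqref{eq:EL} holds. We also require that whenever two distinct points of $\Sigma$ have the same image, either
\begin{enumerate}
\item[(a)] both are interior points of $\Sigma$ and their normals are opposite, or
\item[(b)] both lie on $\del\Sigma$ and the components of their normals tangent to $\del M$ are opposite.
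\end{enumerate}
We call $Z$ the \emph{singular set}.
\end{definition}

\begin{example}\label{ex:model}
In $\bH=\{x_1\le0\}\subset\R^{n+1}$ take $h=0$ and $\beta\equiv\theta\in(0,\pi/2)$. Put
\[
\nu^\pm=\cos\theta\,e_1\pm\sin\theta\,e_{n+1},\qquad P^\pm=\{x\in\bH:x\cdot\nu^\pm=0\}.
\]
The half-planes $P^\pm$, oriented by $\nu^\pm$, are capillary. Their union is almost embedded and has double points of type (b). The wall $\del\bH$, taken with both orientations, has double points of type (a).
\end{example}

\subsection{Existence}
A \emph{sweepout} is a family $\{E_t\}_{t\in[0,1]}$ of sets of finite perimeter with $E_0=\emptyset$ and $E_1=M$, such that $t\mapsto\chi_{E_t}\in L^1$ and $t\mapsto\cA(E_t)$ are continuous. The \emph{width} is
\[
\wid=\inf_{\{E_t\}}\ \max_t\cA(E_t).
\]

The size of the singular set is governed by stable cones. Consider $m$-dimensional minimal cones in a half-space of $\R^{m+1}$, with contact angle $\theta$, whose link is smooth, compact, connected, immersed and two-sided. Let $n_\theta$ be the least $m\in\{2,\dots,6\}$ for which there is a stable non-flat cone of this kind, and let $n_\theta=7$ if there is none. Put $n_\beta=\min_{x\in\del M}n_{\beta(x)}$.

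The bound $n_\theta\ge4$ is elementary, and we recall its proof in Section \ref{sec:app}. The classification of stable cones by Wang--Zhang \cite{WZ}, which builds on Chodosh--Edelen--Li \cite{CEL}, states that
\begin{equation}\label{eq:ntheta}
n_\theta\ge5\ \text{ for all }\theta,\qquad n_\theta\ge6\ \text{ if }|\theta-90^\circ|<16.664^\circ,\qquad n_\theta=7\ \text{ if }|\theta-90^\circ|<4.580^\circ.
\end{equation}
We use \eqref{eq:ntheta} only to make the bounds below explicit.

\begin{theorem}[Existence]\label{thm:main}
Let $(M^{n+1},g)$, $n\ge2$, be a smooth, compact, connected Riemannian manifold with possibly empty boundary. Let $h\in C^\infty(M)$, and let $\beta\in C^\infty(\del M)$ take its values in $(0,\pi/2)$ or in $(\pi/2,\pi)$. Then $M$ contains a non-empty almost embedded capillary hypersurface $\Sigma$ whose singular set satisfies
\begin{equation}\label{eq:dim}
\dim_{\cH}(Z\cap\mathring M)\le n-7,\qquad\dim_{\cH}(Z\cap\del M)\le n-n_\beta,
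\end{equation}
where a negative bound means that the set is empty. In particular $\Sigma$ is smooth and compact if $n\le4$, and also if $n\le6$ and $|\beta-90^\circ|<4.580^\circ$.

Moreover, $\Sigma$ realizes the width. There are a locally constant multiplicity $m\colon\Sigma\to\{1,2,\dots\}$ and sets $\Omega\subset M$, $T\subset\del M$ such that $m\Sigma+T$ is the oriented boundary of $\Omega$ and
\[
\wid=\int_\Sigma m\,d\cH^n+\int_T\cos\beta\,d\cH^n-\int_\Omega h\,d\cH^{n+1}.
\]
\end{theorem}

For $n=2$ this removes the genericity assumption of \cite{LZZ} at angles other than $\pi/2$. For $\del M=\emptyset$ it gives a min-max hypersurface for every smooth $h$, without the genericity assumption of \cite{ZZ2} or the sign assumption of \cite{BW}. We single out the Euclidean case.

\begin{cor}\label{cor:euclid}
Let $M\subset\R^{n+1}$ be the closure of a smooth bounded domain, and let $\theta\in(0,\pi)\setminus\{\pi/2\}$. Then $M$ contains a minimal hypersurface with non-empty boundary that meets $\del M$ at angle $\theta$ along its boundary. Its singular set $Z$ satisfies \eqref{eq:dim}, and its image is embedded in $\mathring M\setminus Z$.
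\end{cor}

\begin{remark}[Swapping the phases]\label{rem:swap}
Replacing $(E,h,\beta)$ by $(M\setminus E,-h,\pi-\beta)$ changes $\cA$ by a constant and reverses $\nu$. We therefore \textbf{assume from now on that $0<\beta<\pi/2$}.
\end{remark}

\begin{remark}
In a general manifold $\del\Sigma$ may be empty. We make no claim about the Morse index or about multiplicity one. Angle functions that attain the value $\pi/2$ are not covered here, and that value is also excluded from the $\eps$-regularity theorem of \cite{DEGL} on which we rely.
\end{remark}

\subsection{Compactness}
The proof requires a compactness theorem for stable solutions with varying metric and data. See Theorem \ref{thm:compact} for the full statement.

\begin{theorem}[Compactness]\label{thm:teaser}
Let $(g_k,h_k,\beta_k)\to(g,h,\beta)$ smoothly, and let $U\subset M$ be relatively open. Let $E_k$ be stable critical points in $U$ of the corresponding energies, with bounded perimeters, whose interfaces are smooth embedded capillary hypersurfaces outside negligible sets. Then a subsequence of the interfaces converges, possibly with multiplicity, to an almost embedded capillary hypersurface in $U$ that satisfies \eqref{eq:dim}. The convergence is smooth outside a closed set satisfying \eqref{eq:dim}.
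\end{theorem}

In a Euclidean half-space, with $h=0$ and constant $\beta$, this is due to Wang--Zhang \cite{WZ}. A Riemannian theory with wetting and potential energies is asked for in \cite[Question 1.21]{BLPS}.

\subsection{Idea of proof and plan of the paper}
Section \ref{sec:prelim} fixes notation and recalls the results of De Masi--Edelen--Gasparetto--Li \cite{DEGL}. The idea we take from that paper is that boundary regularity does not require minimality. Once the interface and the weighted wet region are combined into a single varifold, as in \cite{KT}, stationarity and closeness to a capillary half-plane suffice. A related theorem was proved by Wang \cite{Wang}.

\vspace{2mm}
\textbf{Compactness.} Section \ref{sec:compact} extends known methods to our setting. We use the tilt function of Wang--Zhang \cite{WZ} and their way of truncating it, and we give a short proof of their differential inequality. A De Giorgi iteration in the manner of Bellettini \cite{Bel} (see also \cite{BLPS}) then gives a sheeting theorem. We iterate on the sizes of superlevel sets, so the error terms coming from $g$, $h$ and $\beta$ need only be bounded. The slicing and dimension reduction follow Schoen--Simon \cite{SS}.

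\vspace{2mm}
\textbf{Penalization.} The main new step is in Section \ref{sec:am}. Min-max theory produces sets $E_k$ that are almost minimizing up to errors $\eps_k\to0$. In the usual argument one minimizes $\cA$ locally, starting from $E_k$, and obtains in the limit a smooth \emph{replacement}. One must then show that the replacement equals the original limit. This requires gluing and unique continuation, and it is where the genericity assumptions of \cite{ZZ2,LZZ} are needed to control touching.

We minimize instead
\[
\cA(F)+\sqrt{\eps_k}\,\bd(F,E_k)^2,
\]
where $\bd$ is a weak Hilbert distance that detects both a set and its energy measure. The minimizers $F_k$ have the same limit as the $E_k$, so there is nothing to glue. The penalty is not controlled by the volume of a symmetric difference, so $F_k$ is not known to be an almost minimizer in the sense of De Philippis--Maggi \cite{DM1}. However, $F_k$ is exactly stationary for a Gauss energy with the same contact angle in a nearby conformal metric. Thus \cite{DEGL} applies to it, and then so does the compactness theorem. This use of a penalty is related to the smooth variational principle \cite{BP} and to the selection principle of Cicalese--Leonardi \cite{CL}.

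\vspace{2mm}
\textbf{Min-max.} In Section \ref{sec:minmax} we construct the sets $E_k$ by a self-contained version of the Almgren--Pitts argument, using pairs of open sets as in Colding--De Lellis \cite{CD}. The results stated above are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We regard $M$ as a domain in a closed manifold $\widetilde M$. We extend the \emph{data} $(g,h,\beta)$ smoothly, keeping $0<\beta<\pi/2$, and we extend $N$ to a smooth vector field with $|N|\le1$. Open subsets of $M$ are always relatively open. A vector field is \emph{tangential} if it is tangent to $\del M$ along $\del M$. We omit Hausdorff measures from integrals when they are clear.

By \emph{flat data} we mean the Euclidean metric with $h=0$ and $\beta\equiv\theta$, either on $\R^{n+1}$ (the \emph{interior case}) or on $\bH$ (the \emph{boundary case}). Blow-ups at $x$ are taken in coordinates that flatten $\del M$ and make $g(x)$ Euclidean. The rescaled data then converge smoothly to flat data.

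\subsection{Sets of finite perimeter}
Let $\cC$ be the class of sets of finite perimeter in $\widetilde M$ that are contained in $M$, modulo null sets. We refer to \cite{Maggi} for their basic theory. For $E\in\cC$ put $\Sigma_E=\del^*E\cap\mathring M$, $T_E=\del^*E\cap\del M$, and
\begin{equation}\label{eq:mu}
\mu_E=\cH^n\llcorner\Sigma_E+\cos\beta\,\cH^n\llcorner T_E=\cos\beta\,|D\chi_E|+(1-\cos\beta)|D\chi_E|\llcorner\mathring M.
\end{equation}
Thus $\cA(E)=\mu_E(M)-\int_Eh$. Let $V_E$ be the rectifiable varifold with weight $\mu_E$. The first variation along a tangential field $X$ is
\[
\delta\cA_E(X)=\int_{\Sigma_E}\big(\dive_{\Sigma_E}X-h\,g(X,\nu)\big)+\int_{T_E}\dive_{\del M}(\cos\beta\,X).
\]
Since $\cos\beta>0$, we have
\begin{equation}\label{eq:deltaV}
|\delta V_E(X)-\delta\cA_E(X)|\le C\int|X|\,d\mu_E.
\end{equation}

Both terms on the right of \eqref{eq:mu} are lower semicontinuous on open sets. Hence
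\begin{equation}\label{eq:lsc}
E_i\to E\text{ in }L^1\ \text{ and }\ \mu_{E_i}\to\mu\quad\Longrightarrow\quad\mu\ge\mu_E.
\end{equation}
If $\mu=\mu_E$, the two terms converge separately. Reshetnyak's continuity theorem then gives $V_{E_i}\to V_E$, $\cH^n\llcorner\Sigma_{E_i}\to\cH^n\llcorner\Sigma_E$, and $\delta\cA_{E_i}(X)\to\delta\cA_E(X)$.

Fix functions $\phi_j\in C^\infty(\widetilde M)$, $j\ge1$, whose span is dense in $C^0$, with $\|\phi_j\|_{C^j}\le2^{-j}$ and with $\phi_1$ a non-zero constant. Define
\begin{equation}\label{eq:d}
\bd(E,F)^2=\sum_j\big(\mu_E(\phi_j)-\mu_F(\phi_j)\big)^2+\sum_j\Big(\int_E\phi_j-\int_F\phi_j\Big)^2.
\end{equation}
By \eqref{eq:lsc}, $\bd(E_i,E)\to0$ if and only if $E_i\to E$ in $L^1$ and $\cA(E_i)\to\cA(E)$. So sweepouts are exactly the continuous paths from $\emptyset$ to $M$ in $(\cC,\bd)$.

\subsection{Regularity of stationary sets}
Let $V^{(\theta)}=[P^+]+\cos\theta\,[\{x_1=0,\ x_{n+1}<0\}]$. The following is the special case that we need of \cite[Theorem 1.15 and Theorem 3.1(3)]{DEGL}.

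\begin{theorem}[De Masi--Edelen--Gasparetto--Li]\label{thm:DEGL}
Let $E$ be a set of finite perimeter in $B_1\cap\bH$ with $\delta\cA_E(X)=0$ for all tangential $X\in C^1_c(B_1)$.
\begin{enumerate}
\item For $\theta\in(0,\pi/2)$ there is $\gamma>0$, and for every $\eps>0$ there is $\delta>0$, with the following property. Suppose that $V_E$ is within varifold distance $\delta$ of $V^{(\theta)}$, and that $|g-g_{eucl}|_{C^1}$, $|\beta-\theta|_{C^1}$ and $|h|_{C^0}$ are at most $\delta$. Then $\overline{\Sigma_E}\cap B_\gamma$ is a hypersurface with boundary that meets $\del\bH$ at angle $\beta$. It is a graph over the plane of $P^+$ with $C^{1,1/2}$ norm at most $\eps$.
\item If $x\in\overline{\Sigma_E}\cap\del\bH\cap B_1$ and the density of $\mu_E$ at $x$ is less than $1$, then
\[
\liminf_{r\to0}r^{-n}\cH^n(\Sigma_E\cap B_r(x))>0.
\]
\end{enumerate}
\end{theorem}

For graphs, \eqref{eq:EL} is a quasilinear elliptic equation in divergence form with a conormal boundary condition. Since our data are smooth, Schauder theory turns $C^{1,1/2}$ bounds into bounds on all derivatives, up to the wall.

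\subsection{Stable configurations}
An \emph{oriented varifold} $W$ in $U$ is a Radon measure on the unit tangent bundle of $U$. We write $\|W\|$ for its weight, and $|W|$ for the varifold obtained by replacing each unit vector $\nu$ with $\nu^\perp$.

\begin{definition}\label{def:config}
A \emph{configuration} in $U$ is a pair $(W,T)$ with the following properties. The oriented varifold $W$ is the image of $m\cH^n$ under $p\mapsto(p,\nu(p))$, for an almost embedded capillary hypersurface $\Sigma$ in $U$ and a locally constant $m\colon\Sigma\to\{1,2,\dots\}$. The set $T\subset U\cap\del M$ is Borel. For all tangential $X\in C^1_c(U)$,
\begin{equation}\label{eq:stat}
\int\big(\dive_{\nu^\perp}X-h\,g(X,\nu)\big)\,dW+\int_T\dive_{\del M}(\cos\beta\,X)=0.
\end{equation}
The \emph{energy measure} of $(W,T)$ is $\mu=\|W\|+\cos\beta\,\cH^n\llcorner T$.

Let $A=\nabla\nu$, and let $\eta$ be the outer conormal of $\del\Sigma$. The configuration is \emph{$\Lambda$-stable} if
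\begin{equation}\label{eq:stab}
\int_\Sigma|A|^2\varphi^2-\int_{\del\Sigma}\cot\beta\,A(\eta,\eta)\varphi^2\le\int_\Sigma\big(|\nabla\varphi|^2+\Lambda^2\varphi^2\big)+\Lambda\int_{\del\Sigma}\varphi^2
\end{equation}
for all Lipschitz functions $\varphi$ with compact support in $\Sigma$.
\end{definition}

Almost embeddedness implies that $p\mapsto(p,\nu(p))$ embeds $\Sigma$ onto the part of $\spt W$ over $U\setminus Z$. So $W$ determines $\Sigma$ and $m$, and being a configuration is a local property. Rescaling $B_r$ to unit size turns $\Lambda$ into $r\Lambda$. Along $\del\Sigma$ we have
\begin{equation}\label{eq:N}
N=\cos\beta\,\nu+\sin\beta\,\eta.
\end{equation}

We record some standard facts. They hold on compact subsets of $U$, with constants that depend on bounds for the data and for the mass of $\mu$.

By \eqref{eq:stat}, the rectifiable varifold with weight $\mu$ has free boundary in $\del M$ and bounded mean curvature. The interior and boundary monotonicity formulas (\cite{Allard,GJ}, \cite[Section 2.4]{DEGL}) show that the blow-ups of $\mu$ are cones, and that
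\begin{equation}\label{eq:upper}
\mu(B_r(x))\le Cr^n.
\end{equation}
Since $Z$ is negligible, \eqref{eq:upper} gives Lipschitz functions $0\le\chi_i\le1$ that vanish near $Z$, converge to $1$ off $Z$, and satisfy $\int|\nabla\chi_i|^2\,d\|W\|\to0$ locally. We call these the \emph{cutoffs}. They show, for instance, that \eqref{eq:stab} persists if $\Sigma$ is extended smoothly across part of $Z$.

Let $\psi\ge0$ be Lipschitz with compact support in $\Sigma$. The divergence theorem for $\psi N$ and \eqref{eq:N} give the first inequality below. The second then follows from the Sobolev inequality of \cite{HS}:
\begin{equation}\label{eq:sob}
\int_{\del\Sigma}\psi\le C\int_\Sigma(|\nabla\psi|+\psi),\qquad\Big(\int_\Sigma\psi^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le C\int_\Sigma(|\nabla\psi|+\psi).
\end{equation}
By the cutoffs, both remain true for bounded, locally Lipschitz $\psi$ whose support meets $Z$. For $x\in\Sigma$ the function $a(r)=\cH^n(\Sigma\cap B_r(x))$ therefore satisfies $a^{(n-1)/n}\le C(a'+a)$. Hence, for small $r$,
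\begin{equation}\label{eq:lower}
\cH^n(\Sigma\cap B_r(x))\ge r^n/C.
\end{equation}

The first inequality in \eqref{eq:sob}, summed over components with multiplicity, bounds $\int_{\del\Sigma}m$ locally. So $|W|$ has locally bounded first variation in $\widetilde M$, and by \eqref{eq:stat} the set $T$ has locally bounded perimeter in $\del M$. Consequently, every sequence of configurations with smoothly converging data and locally bounded mass has a subsequence such that $W_k\to W$ as measures and $T_k\to T$ in $L^1_{loc}$. The limit pair satisfies \eqref{eq:stat}, and $|W|$ is integral by Allard's compactness theorem \cite{Allard}. In particular, the monotonicity formulas also apply to the limit pair.

\section{Compactness of stable configurations}\label{sec:compact}

The goal of this section is the following theorem. We first prove a sheeting theorem near the simplest cones (Proposition \ref{prop:sheet}). We then show that every limit cone with $n-1$ directions of symmetry is one of these (Lemma \ref{lem:book}), and conclude by dimension reduction.

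\begin{theorem}[Compactness and regularity]\label{thm:compact}
Let $(g_k,h_k,\beta_k)\to(g,h,\beta)$ smoothly. Let $(W_k,T_k)$ be $\Lambda$-stable configurations in $U$ for these data, with locally bounded mass. Then a subsequence converges to a $\Lambda$-stable configuration $(W,T)$ in $U$ whose singular set $Z$ satisfies \eqref{eq:dim}. The convergence is smooth, possibly with multiplicity, in $U\setminus Z$.
\end{theorem}

For flat data, a \emph{model} is an oriented varifold $W_0$, possibly zero, such that $|W_0|$ is integral and one of the following holds.
\begin{enumerate}
\item[(I)] The measure $\|W_0\|$ is supported in a hyperplane $e^\perp$. In the boundary case we require $e=e_1$.
\item[(II)] We are in the boundary case and, after a rotation fixing $e_1$, $W_0$ is a combination of the oriented half-planes $(P^\pm,\nu^\pm)$ of Example \ref{ex:model}.
\end{enumerate}

\subsection{Tilt functions}
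For a function $G$ on $S^n$ and a symmetric endomorphism $A$ of $T_\nu S^n$, put
\[
\cL_AG=\tr\big(A^2(\nabla^2G+G\,\mathrm{Id})\big).
\]
This is $(\Delta+|A|^2)G(\nu)$ on a minimal hypersurface of $\R^{n+1}$, and it vanishes if $G$ is linear. We always extend functions from $S^n$ to $\R^{n+1}$ homogeneously of degree one. Then $\cL_AG=\tr(A^2D^2G|_{\nu^\perp})$.

Put $G_0=1-\cos\theta\,\nu_1$ in the boundary case, as in \cite{LZZ}, and $G_0=1$ in the interior case. Then $\cL_AG_0=|A|^2$. In the boundary case $\del_1G_0=\nu_1-\cos\theta$.

The next lemma is Schoen's inequality for type (I), see \cite{SS}. For type (II) it is due to Wang--Zhang \cite{WZ}.

\begin{lemma}\label{lem:tilt}
For each type of model there is a continuous function $G\ge0$ on $S^n$ with the following properties. It vanishes exactly at $\pm e$ for type (I), and exactly at $\nu^\pm$ for type (II). Where $G>0$, it is smooth in $(\nu,\theta)$ and
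\[
\cL_AG\ge c|A|^2\quad\text{for all trace-free }A,
\]
with $c>0$ locally uniform in $\theta$. In the boundary case, $\del_1G=0$ on $\{\nu_1=\cos\theta,\ G>0\}$.
\end{lemma}

\begin{proof}
If $\Phi$ is a vector-valued function and $\Pi$ is the orthogonal projection onto $\Phi^\perp$, then
\begin{equation}\label{eq:norm}
|\Phi|\,\cL_A|\Phi|=\Phi\cdot\cL_A\Phi+|\Pi\circ d\Phi\circ A|^2.
\end{equation}

For type (I) take $G=|\Phi|$ with $\Phi=\nu-(\nu\cdot e)e$. Then $\Pi\circ d\Phi$ is the projection of $\nu^\perp$ onto its hyperplane $\{e,\nu\}^\perp$. So the right side of \eqref{eq:norm} equals $|A|^2-|Av|^2$ for a unit vector $v$. This is at least $|A|^2/n$ because $A$ is trace-free. If $e=e_1$, then $\del_1G=0$ everywhere.

For type (II) put
\[
Q=\sqrt{(1-\nu\cdot\nu^+)(1-\nu\cdot\nu^-)}=\tfrac12|\nu-\nu^+||\nu-\nu^-|,\qquad\Phi=(\nu_2,\dots,\nu_n,\sqrt\kappa\,Q),
\]
and $G=|\Phi|$, where $\kappa>0$ will be small. Since $Q^2=G_0^2-\sin^2\theta\,\nu_{n+1}^2$, the assertion about $\del_1G$ follows from the formula for $\del_1G_0$.

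Fix $\nu\ne\nu^\pm$ and a $3$-dimensional subspace $Y$ containing $e_1$, $e_{n+1}$ and $\nu$. Put $R^2=\sum_i|Av_i|^2$, where $\{v_i\}$ is an orthonormal basis of $Y^\perp$. The $v_i$ lie in $\mathrm{span}(e_2,\dots,e_n)$, and the vectors $(v_i,0)$ are orthogonal to $\Phi$. Hence \eqref{eq:norm} gives
\begin{equation}\label{eq:tilt1}
G\cL_AG\ge R^2+\kappa\,Q\cL_AQ.
\end{equation}
Let $A_0$ be the trace-free part of the compression of $A$ to the $2$-plane $Y\cap\nu^\perp$, extended by zero. Then $|A-A_0|\le CR$, and $A_0^2$ is $\frac12|A_0|^2$ times the projection onto that plane.

On the $2$-sphere $S^n\cap Y$ we have $\Delta\log(1-\nu\cdot\nu^\pm)=-1$, and so $\Delta\log Q=-1$. With derivatives taken on this $2$-sphere,
\[
Q\cL_{A_0}Q=\tfrac12|A_0|^2\,Q(\Delta Q+2Q)=\tfrac12|A_0|^2\big(Q^2+|\nabla Q|^2\big)\ge c|A_0|^2.
\]
The last step holds because $|\nabla Q|\to\sin\theta$ at the zeros of $Q$. The tensor $Q\nabla^2Q=\frac12\nabla^2(Q^2)-\nabla Q\otimes\nabla Q$ is bounded on $S^n\setminus\{\nu^\pm\}$. It follows that
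\[
Q\cL_AQ\ge c|A|^2-C|A|R\ge\tfrac c2|A|^2-C'R^2.
\]
Now take $\kappa=1/C'$ in \eqref{eq:tilt1}.
\end{proof}

\subsection{Sheeting}
Consider a $1$-stable configuration in $B_2$ or $B_2\cap\bH$, with bounded mass and with data close to flat data in $C^3$. Choose a $g$-orthonormal frame that is close to the standard one and, in the boundary case, has first vector $N$ along the wall. This frame identifies $\nu$ with a map $\Sigma\to S^n$. We evaluate $G$ and $G_0$ at $\nu$ and at $\theta=\beta(x)$, and regard them as functions on $\Sigma$.

\begin{lemma}\label{lem:cacc}
We have $\int_{\Sigma\cap B_1}|A|^2\le C$. Let $\tau>0$ be small, let $t\in[\tau/2,\tau]$, and put $u=G-tG_0$. Then for all Lipschitz $\zeta$ supported in $\overline{B_1}$,
\begin{equation}\label{eq:cacc}
\int_\Sigma u_+|A|^2\zeta^2\le C(\tau)\int_{\{u>0\}}\big(|\nabla\zeta|^2+(1+|A|)\zeta^2\big).
\end{equation}
\end{lemma}

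\begin{proof}
Let $u$ be $G-tG_0$ or $G_0$, and write $u=\mathsf u(\nu,x)$. On $\{u>0\}$ the derivatives of $\mathsf u$ are bounded in terms of $\tau$, so $|\nabla u|\le C(1+|A|)$ there. Since $H=h$, both $H$ and $\nabla H$ are bounded. By the Codazzi equation, the components of $\nu$ satisfy $d\nu=A+O(1)$ and $\Delta\nu=-|A|^2\nu+O(1+|A|)$. Apply Lemma \ref{lem:tilt} to the trace-free part of $A$. For small $\tau$ we get
\begin{equation}\label{eq:int}
\Delta u+|A|^2u=\cL_A\mathsf u+O(1+|A|)\ge c|A|^2-C\quad\text{on }\{u>0\}.
\end{equation}

Differentiating $g(\nu,N)=\cos\beta$ along $\del\Sigma$ gives $A\eta=A(\eta,\eta)\eta+O(1)$. By \eqref{eq:N}, in our frame $\eta=(e_1-\cos\beta\,\nu)/\sin\beta$. On $\del\Sigma$ we have $D\mathsf u\cdot e_1=0$, and homogeneity gives $D\mathsf u\cdot\nu=u$. Therefore
\begin{equation}\label{eq:bdry}
\del_\eta u+\cot\beta\,A(\eta,\eta)u=O(1)\quad\text{on }\del\Sigma\cap\{u>0\}.
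\end{equation}

Suppose first that $\zeta$ vanishes near $Z$. Put $\varphi=u_+\zeta$ in \eqref{eq:stab}, and use
\[
\int_\Sigma|\nabla(u_+\zeta)|^2=\int_\Sigma\big(u_+^2|\nabla\zeta|^2-u_+\zeta^2\Delta u\big)+\int_{\del\Sigma}u_+\zeta^2\del_\eta u.
\]
With \eqref{eq:int} and \eqref{eq:bdry}, this gives
\[
c\int_\Sigma u_+|A|^2\zeta^2\le C\int_{\{u>0\}}(|\nabla\zeta|^2+\zeta^2)+C\int_{\del\Sigma}u_+\zeta^2.
\]
The trace inequality in \eqref{eq:sob} now yields \eqref{eq:cacc} for such $\zeta$. The function $G_0$ has a positive lower bound, so for $u=G_0$ the term linear in $|A|$ can be absorbed. The cutoffs then give the $L^2$ bound on $A$, and with it \eqref{eq:cacc} for general $\zeta$.
\end{proof}

\begin{prop}[Sheeting]\label{prop:sheet}
For every model $W_0$ there are $\delta,\gamma,C>0$ with the following property. Let $(W,T)$ be a $1$-stable configuration in $B_2$ or $B_2\cap\bH$. Suppose that its data are within $\delta$ of the flat data in $C^3$, and that $W$ is within $\delta$ of $W_0$ in a fixed metric for weak convergence.

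Then in $B_\gamma$ the hypersurface $\Sigma$ extends smoothly across $Z$ and remains almost embedded. It consists there of at most $C$ graphs, with $C^{1,1/2}$ norms at most $C$. For type (I) these are graphs over $e^\perp$ and have no boundary. For type (II) they are graphs over $\{x_{n+1}=0\}\cap\bH$.

If a sequence of configurations with smoothly converging data satisfies these hypotheses, then a subsequence converges smoothly in $B_\gamma$ to an almost embedded capillary hypersurface with multiplicity.
\end{prop}

\begin{proof}
\emph{Step 1: given a small $\tau>0$, if $\delta$ is small then $G\le\tau G_0$ on $\Sigma\cap B_{1/2}$.} Put
\[
t_j=\tau(1-2^{-j-1}),\quad r_j=\tfrac12+2^{-j-1},\quad u_j=G-t_jG_0,\quad S_j=\{u_j>0\}\cap B_{r_j},\quad y_j=\int_{S_j}(1+|A|).
\]
Let $\zeta_j$ equal $1$ on $B_{r_{j+1}}$ and vanish outside $B_{r_j}$, with $0\le\zeta_j\le1$ and $|\nabla\zeta_j|\le C2^j$. On $S_{j+1}$ we have $u_j\ge c\tau2^{-j}$. Apply \eqref{eq:cacc} to $u_j$ and $\zeta_j$, and apply \eqref{eq:sob} to $(u_j)_+\zeta_j$. With constants depending on $\tau$, we obtain
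\[
\int_{S_{j+1}}(1+|A|)^2\le C8^jy_j,\qquad\cH^n(S_{j+1})^{\frac{n-1}n}\le C4^jy_j.
\]
By the Cauchy--Schwarz inequality,
\[
y_{j+1}\le C^{j+1}y_j^{1+\frac1{2(n-1)}}.
\]
So $y_j\to0$ if $y_0$ is small enough. Lemma \ref{lem:cacc} gives $y_0\le C\cH^n(S_0)^{1/2}$. This tends to $0$ with $\delta$, because $G$ vanishes on $\spt W_0$ for the flat data. Step 1 follows.

\emph{Step 2: decomposition into graphs.} By Step 1, $\Sigma\cap B_{1/2}$ is the disjoint union of two open sets $\Sigma^\pm$, on which $\nu$ is close to $\pm e$ for type (I), or to $\nu^\pm$ for type (II). Each of $\Sigma^\pm$ is embedded, since neither alternative in Definition \ref{def:cap} can hold for two nearby normals. For type (I) there are no boundary points, because $G=\sin\beta>\tau G_0$ on $\del\Sigma$. For type (II) the tangent planes are transverse to the wall, so only boundary points of $\Sigma$ lie on it.

Let $\pi$ be the projection along $e$ for type (I), and along $e_{n+1}$ for type (II). Let $D$ be a disc, respectively a half-disc, centered at $0$ in its image, with a small radius that depends only on $\theta$. We work in the cylinder $D\times(-\frac14,\frac14)$. By \eqref{eq:lower}, $\Sigma$ lies close to $\spt\|W_0\|$, so it stays away from the ends of this cylinder.

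The set $\pi(Z)$ is closed and $\cH^{n-1}$-null, so $D\setminus\pi(Z)$ is connected. Over this set, $\pi|_{\Sigma^\pm}$ is a proper local diffeomorphism, hence a finite covering. As $\Sigma^\pm$ is embedded, ordering each fiber by height trivializes the covering. The resulting functions have bounded gradient, so they extend to Lipschitz functions on $D$. By the cutoffs they are weak solutions of \eqref{eq:EL}. Their graphs contain all of $\Sigma^\pm$ in the cylinder, because the part of $\Sigma^\pm$ over $\pi(Z)$ is nowhere dense. Their number is bounded by \eqref{eq:upper}.

For type (I), interior elliptic estimates give the $C^{1,1/2}$ bounds. For type (II), the region below a graph of $\Sigma^+$ is stationary for $\cA$. After $D$ is rescaled to a fixed size, the varifold of this region is as close as we wish to $V^{(\theta)}$, provided $\tau$ and then $\delta$ are small. Theorem \ref{thm:DEGL}(1) gives the bounds. The same applies to the region above a graph of $\Sigma^-$. After shrinking $D$, all the graphs are smooth.

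\emph{Step 3: almost embeddedness.} Graphs with the same orientation are ordered and solve the same equation and boundary condition. By the strong maximum principle and the Hopf lemma, they are disjoint or equal.

Two graphs with opposite orientations cannot meet transversally at an interior point. Otherwise they would do so along an $(n-1)$-dimensional set, and hence at a point outside $Z$. For type (I) this gives alternative (a) at every double point. For type (II) such graphs have different slopes everywhere, so they are disjoint off the wall, and hence ordered. Their boundaries are then tangent wherever they meet, which is alternative (b).

For a sequence, the graphs subconverge smoothly by the Schauder estimates. Ordering passes to the limit. A transversal interior intersection of two limit graphs would force one along the sequence. So the same reasoning applies to the limit, once equal graphs with equal orientations are identified and their multiplicities added.
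\end{proof}

\begin{remark}
For type (I) at the wall, Step 1 is a counterpart of the boundary rigidity theorem in \cite[Section 3.1]{DEGL}. In both cases, small tilt relative to the wall decays superlinearly and excludes a contact line. Here stability takes the place of the assumption that the density is less than one.
\end{remark}

\subsection{Cones and dimension reduction}
A \emph{flat limit} is a pair $(W,T)$ on $\R^{n+1}$ or $\bH$ that is a limit of $\Lambda_k$-stable configurations on an exhausting sequence of open sets, where $\Lambda_k\to0$ and the data converge smoothly to flat data. By a diagonal argument, limits of flat limits are flat limits. So are the blow-ups of any limit of $\Lambda$-stable configurations. In the boundary case, all subspaces $L$ below are contained in $\del\bH$.

\begin{lemma}\label{lem:book}
Let $(W,T)$ be a flat limit whose energy measure is a cone and is invariant under translations along an $(n-1)$-dimensional subspace $L$. Then $W$ is a model.
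\end{lemma}

\begin{proof}
Since $|W|$ is integral, $\|W\|$ is supported in finitely many half-planes bounded by $L$. Near each point outside $L$, $W$ is a model of type (I). By Proposition \ref{prop:sheet}, the approximating hypersurfaces $\Sigma_k$ converge smoothly away from $L$, as finitely many sheets over each of these half-planes.

Write points as $(z,y)\in L^\perp\times L$, and let $s>0$ be small. By \eqref{eq:upper}, the area of $\Sigma_k$ in $\{|z|\le s,\ |y|<\frac12\}$ is at most $Cs$. By Lemma \ref{lem:cacc}, the integral of $|A|$ over this region is at most $Cs^{1/2}$. The projection of the singular set of $\Sigma_k$ to $L$ is null. The coarea formula and Sard's theorem therefore give points $y_k$ such that
\[
\Gamma_k=\Sigma_k\cap\{y=y_k,\ |z|\le s\}
\]
is a compact immersed $1$-manifold with $\int_{\Gamma_k}|A|\le Cs^{1/2}$. For large $k$, each sheet contributes one endpoint of $\Gamma_k$ on the circle $\{|z|=s\}$. All other endpoints lie on $\del\Sigma_k$.

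Follow the arc of $\Gamma_k$ that starts on a given sheet, whose normal converges to $\nu_0\in L^\perp$. Along this arc $|\nu-\nu_0|\le Cs^{1/2}+o(1)$, so the arc is nearly a straight segment directed at $z=0$. It either ends near the antipodal point of the circle or ends on $\del\Sigma_k$. In the second case $|\nu_0\cdot e_1-\cos\theta|\le Cs^{1/2}+o(1)$. Only finitely many normals $\nu_0$ occur, so for small $s$ this forces $\nu_0\cdot e_1=\cos\theta$.

In the interior case all these arcs are close to diameters. Two arcs with different directions would cross at a point where their normals are not opposite, contrary to Definition \ref{def:cap}. So $W$ has type (I).

In the boundary case, an arc that starts over a half-plane in the wall has $\nu_0=\pm e_1$, so it runs across the whole half-disc. An arc that starts over any other half-plane cannot reach the antipodal point, which lies outside $\bH$. It therefore ends on the wall, and after a rotation $\nu_0\in\{\nu^+,\nu^-\}$. Arcs of the two kinds would have to meet in the closed half-disc. The meeting point would be an interior point of $\Sigma_k$ on the first arc, and the normals there would not be opposite. So only one kind occurs, and $W$ has type (I) or type (II).
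\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Pass to a limit pair $(W,T)$ with energy measure $\mu$. For this pair, and for every flat limit, call a point \emph{regular} if some tangent cone of the energy measure there is invariant along an $(n-1)$-dimensional subspace. Let $\sing\mu$ be the set of the remaining points.

At a regular point some blow-up of $W$ is a model, by Lemma \ref{lem:book}. Proposition \ref{prop:sheet} then applies, at a fixed small scale, to all approximating configurations with large $k$. So near the point, $W$ is given by a smooth almost embedded capillary hypersurface with multiplicity, and the convergence is smooth.

Conversely, suppose that $W$ has this form near a point. Its blow-up there is a model that is invariant along some $(n-1)$-dimensional subspace $L$. By \eqref{eq:stat}, the characteristic function of any blow-up of $T$ is locally constant off $L$. So the point is regular.

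It follows that $\sing\mu$ is closed. It is also upper semicontinuous under convergence of limit pairs, because the hypotheses of Proposition \ref{prop:sheet} are open.

Off $\sing\mu$ the inequality \eqref{eq:stab} passes to the limit. To see this, let $\varphi$ be smooth and compactly supported in one component of $\Sigma$. Extend it to the unit tangent bundle so that it vanishes on the other components. Test on $\Sigma_k$ with $\varphi(p,\nu_k(p))$, weighting components by their multiplicities, and let $k\to\infty$. For flat limits this gives \eqref{eq:stab} with $\Lambda=0$.

It remains to prove \eqref{eq:dim} for $Z=\sing\mu$. Since $n_\beta\ge4$, this will also show that $Z$ is negligible. We prove the interior bound first, for all limit pairs, and then the boundary bound.

Suppose that the bound fails. Federer's dimension reduction \cite[Appendix A]{Simon}, with translations along the wall in the boundary case, gives a flat limit $(W',T')$ and a subspace $L$ of dimension $n-m$ such that:
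\begin{itemize}
\item the energy measure $\mu'$ is a cone and is invariant along $L$;
\item in the interior case, $m\le6$ and $\sing\mu'=L$;
\item in the boundary case, $m<n_\beta\le n_\theta$ and $\sing\mu'\cap\del\bH=L$, where $\theta$ is a value of $\beta$.
\end{itemize}
Since $0$ is singular, $m\ge2$. In the boundary case, a singular point off the wall would generate a set of such points of dimension $n-m+1>n-7$. This contradicts the interior bound. So $\sing\mu'=L$ in both cases.

The position vector and the vectors of $L$ are tangent to the hypersurface of $W'$. This hypersurface is therefore the product of $L$ with an $m$-dimensional cone over a compact immersed link. Using test functions that vary slowly along $L$, we see that this cone is stable. Each of its components is flat, by Simons' theorem \cite{Simons} in the interior case and by the definition of $n_\theta$ in the boundary case.

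Thus $W'$ consists of hyperplanes in the interior case. In the boundary case it consists of copies of the wall and of half-planes with contact angle $\theta$. Each of the following pairs violates Definition \ref{def:cap} along an $(n-1)$-dimensional set, and hence at a point outside $L$: two distinct hyperplanes; a half-plane and the wall; two half-planes with different boundaries. So $W'$ is a smooth model and $0$ is regular, a contradiction.
\end{proof}

\section{Regularity of almost minimizing limits}\label{sec:am}

We now show that limits of almost minimizing sets are stable configurations. We use the following variant of Pitts' notion \cite{Pitts}, in which each step of a deformation is confined to a small set.

\begin{definition}\label{def:am}
A \emph{$\rho$-chain} is a finite sequence in $\cC$ in which any two consecutive sets agree outside a compact set of diameter at most $\rho$.

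An \emph{$(\eps,\rho)$-descent} of $E$ in an open set $U$ is a $\rho$-chain $E=F_0,\dots,F_l$ whose members agree with $E$ outside a compact subset of $U$, and which satisfies
\[
\cA(F_i)<\cA(E)+\eps\quad\text{for all }i,\qquad\cA(F_l)<\cA(E)-3\eps.
\]
If there is no such descent, $E$ is \emph{$(\eps,\rho)$-almost minimizing} in $U$.
\end{definition}

\begin{theorem}\label{thm:am}
Let $E_k$ be $(\eps_k,\rho_k)$-almost minimizing in $U$, where $\eps_k\to0$ and $\rho_k>0$. Suppose that $E_k\to\Omega$ in $L^1$ and $\mu_{E_k}\to\mu$ on $M$. Then there is a unique configuration $(W,T)$ in $U$ such that
\begin{equation}\label{eq:ident}
\mu\llcorner U=\|W\|+\cos\beta\,\cH^n\llcorner T,\qquad\int_\Omega\dive X=\int g(X,\nu)\,dW+\int_Tg(X,N)
\end{equation}
for all $X\in C^1_c(U)$. It is $\Lambda$-stable, with $\Lambda$ depending only on $M$ and the data, and it satisfies \eqref{eq:dim}.
\end{theorem}

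\begin{proof}[Proof of Theorem \ref{thm:am} given Sections \ref{sec:pen} and \ref{sec:reg}]
We first prove uniqueness. The measure $\|W\|$ has integer density and $0<\cos\beta<1$. So, up to a null set, $T$ is the set of points of $U\cap\del M$ where the density of $\mu$ is not an integer. Then \eqref{eq:ident} determines $\|W\|$ and the vector measure $X\mapsto\int g(X,\nu)\,dW$. Over $\|W\|$-a.e.\ point, $W$ charges only two opposite normals. We now know the sum and the difference of their multiplicities, so $W$ is determined.

By uniqueness, it suffices to prove existence in each open set $U'\Subset U$. Lemma \ref{lem:pen} gives sets $F_k$ with $\bd(F_k,E_k)\to0$, so that $F_k\to\Omega$ and $\mu_{F_k}\to\mu$. By Lemma \ref{lem:reg}, their interfaces and wet regions are $\Lambda$-stable configurations in $U'$, for data that converge smoothly to $(g,h,\beta)$. Theorem \ref{thm:compact} gives a limit configuration with the required properties. The identities \eqref{eq:ident} are the limits of \eqref{eq:mu} and of the divergence theorem for $F_k$.
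\end{proof}

\subsection{The penalized problem}\label{sec:pen}
We begin with a cut-and-paste lemma of a kind that is standard in min-max theory.

\begin{lemma}[Interpolation]\label{lem:interp}
Let $\rho>0$, and let $F_i\to F$ in $L^1$ with $\sup_i\cA(F_i)<\infty$. Along a subsequence there are $\rho$-chains from $F_i$ to $F$ whose members $F'$ all satisfy
\[
F_i\cap F\subset F'\subset F_i\cup F,\qquad\cA(F')\le\cA(F_i)+o(1).
\]
\end{lemma}

\begin{proof}
Represent each set by its points of density one. Cover $M$ by finitely many balls of radius less than $\rho/2$, and let $S$ be the union of their boundary spheres. By the coarea formula, we can choose the radii and a subsequence so that
\[
|D\chi_F|(S)=|D\chi_{F_i}|(S)=0,\qquad\cH^n\big(S\cap(F_i\triangle F)\big)\to0.
\]
The spheres divide $M\setminus S$ into disjoint open sets $O_1,\dots,O_l$ of diameter at most $\rho$. Replace $F_i$ by $F$ in $O_1$, then in $O_2$, and so on. Every set $F'$ obtained in this way satisfies
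\[
\mu_{F'}(M)\le\mu_{F_i}(M)+\sum_{a=1}^l\big(\mu_F(O_a)-\mu_{F_i}(O_a)\big)_++\cH^n\big(S\cap(F_i\triangle F)\big).
\]
The sum tends to $0$ by lower semicontinuity. The volume term of $\cA$ changes by at most $C|F_i\triangle F|$.
\end{proof}

In the next two lemmas $E_k$ is as in Theorem \ref{thm:am}, $U'\Subset U$ is open, $K=\overline{U'}$, and $\lambda_k=\sqrt{\eps_k}$.

\begin{lemma}[Selection]\label{lem:pen}
For large $k$ there are sets $F_k\in\cC$ with $\bd(F_k,E_k)\to0$, and data $(g_k,h_k,\beta)$ converging smoothly to $(g,h,\beta)$, with the following properties. The metric $g_k$ is conformal to $g$, and the Gauss energy $\cA_k$ of these data satisfies
\begin{equation}\label{eq:locmin}
\cA_k(F_k)\le\cA_k(F')+\lambda_k\,\bd(F',F_k)^2
\end{equation}
for every $F'\in\cC$ that agrees with $F_k$ outside $K$ and is sufficiently close to $F_k$ in $L^1$.
\end{lemma}

\begin{proof}
We drop the index $k$ from $E$, $F$, $\eps$, $\rho$ and $\lambda$. Consider the $\rho$-chains that start at $E$ and whose members agree with $E$ outside $K$ and have energy less than $\cA(E)+\eps$. Let $\cF$ be the set of their endpoints. Since $E$ is almost minimizing,
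\begin{equation}\label{eq:floor}
\cA\ge\cA(E)-3\eps\quad\text{on }\cF.
\end{equation}
Put $J(F)=\cA(F)+\lambda\,\bd(F,E)^2$. For a set $F$ with $\cA(F)\le\cA(E)$, define
\[
a_j=\mu_F(\phi_j)-\mu_E(\phi_j),\quad b_j=\int_F\phi_j-\int_E\phi_j,\quad w=1+2\lambda\sum_ja_j\phi_j,\quad f=2\lambda\sum_jb_j\phi_j.
\]
The numbers $a_j$ and $b_j$ are bounded independently of $F$, $j$ and $k$. Hence, for every $l$,
\begin{equation}\label{eq:small}
\|w-1\|_{C^l}+\|f\|_{C^l}\le C_l\lambda.
\end{equation}
In particular $w>0$ for large $k$.

\emph{Step 1: $J$ has a minimizer in $\cF$.} Let $F^i$ be a minimizing sequence with $J(F^i)\le J(E)=\cA(E)$. After passing to a subsequence, $F^i\to F$ in $L^1$ and $\mu_{F^i}\to\mu_F+\xi$, where $\xi\ge0$ by \eqref{eq:lsc}. Since $\cA(F^i)\le\cA(E)$, Lemma \ref{lem:interp} shows that $F\in\cF$. Expanding the squares in \eqref{eq:d},
\[
\lim_iJ(F^i)=J(F)+\int w\,d\xi+\lambda\sum_j\xi(\phi_j)^2\ge J(F).
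\]
So $F$ is a minimizer. From $J(F)\le\cA(E)$ and \eqref{eq:floor} we get $\bd(F,E)^2\le3\eps/\lambda=3\sqrt\eps$.

\emph{Step 2: $F$ is an $L^1$-local minimizer of $J$ among all sets that agree with $E$ outside $K$.} Otherwise there are such sets $F^i\to F$ with $J(F^i)<J(F)$. Then $\cA(F^i)\le\cA(E)$. Reversing the chains of Lemma \ref{lem:interp}, we find that $F^i\in\cF$ for some $i$. This contradicts Step 1.

\emph{Step 3: the new data.} Put $g_k=w^{2/n}g$ and $h_k=w^{-(n+1)/n}(h-f)$. These converge smoothly to $g$ and $h$ by \eqref{eq:small}. Both the interface and the wet region carry the same weight $w$, so the Gauss energy of $(g_k,h_k,\beta)$ is
\[
\cA_k(F')=\int w\,d\mu_{F'}-\int_{F'}(h-f),
\]
where the measures on the right are those of $g$. Expanding the squares once more gives
\[
J(F')-J(F)=\cA_k(F')-\cA_k(F)+\lambda\,\bd(F',F)^2.
\]
So \eqref{eq:locmin} follows from Step 2.
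\end{proof}

\subsection{Regularity and stability of the selected sets}\label{sec:reg}

\begin{lemma}\label{lem:reg}
For large $k$, the oriented interface and the wet region of $F_k$ form a $\Lambda$-stable configuration in $U'$ for the data $(g_k,h_k,\beta)$. The constant $\Lambda$ depends only on $M$ and $(g,h,\beta)$.
\end{lemma}

\begin{proof}
Write $F=F_k$.

\emph{Step 1: stationarity.} Let $\Phi_t$ be the flow of a smooth tangential field supported in $U'$. The $j$-th terms of \eqref{eq:d} for the pair $\Phi_t(F),F$ are at most $Ct^2\|\phi_j\|_{C^1}^2$. So $\bd(\Phi_t(F),F)^2=O(t^2)$, and \eqref{eq:locmin} shows that $F$ is stationary for $\cA_k$ in $U'$. This is \eqref{eq:stat}. In particular the monotonicity formulas hold, and $\mu_F(B_r(x))\le Cr^n$ locally in $U'$.

\emph{Step 2: blow-ups are minimizing.} Fix $x\in U'$. Let $r$ be small, and suppose that $F'\triangle F\Subset B_r(x)$ and $\cA_k(F')\le\cA_k(F)$. Then $\mu_{F'}(B_r(x))\le Cr^n$, so $\bd(F',F)\le Cr^n$. By \eqref{eq:locmin} we conclude that, for all small $r$,
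\[
\cA_k(F)\le\cA_k(F')+Cr^{2n}\quad\text{whenever }F'\triangle F\Subset B_r(x).
\]
The error is $o(r^n)$, so the usual comparison argument applies: glue a competitor into the rescaled sets across a sphere on which the traces converge, and use \eqref{eq:lsc}. It shows that every blow-up $F_\infty$ of $F$ at $x$ locally minimizes the flat energy. With $F_\infty$ itself as the competitor, it also shows that the rescaled energy measures converge to $\mu_{F_\infty}$. Hence the rescaled varifolds and interface measures converge to those of $F_\infty$.

\emph{Step 3: regularity.} We apply the stratification theorem \cite{White} to the density of the energy measure, in $\mathring M$ and on $\del M$. Outside a set of dimension at most $n-3$, which is empty if $n=2$, every $x\in\overline{\Sigma_F}\cap U'$ has a blow-up $F_\infty$ whose energy measure is a cone invariant along an $(n-2)$-dimensional subspace $L$. If $x\in\del M$, then $L\subset\del\bH$. Fix such a point $x$.

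If $x\in\mathring M$, then $F_\infty$ is a half-space, by the interior regularity of perimeter minimizers. Allard's theorem shows that $\Sigma_F$ is smooth near $x$.

Let $x\in\del M$ and $\theta=\beta(x)$. If $F_\infty$ had no interface, the density at $x$ would be $0$ or $\cos\theta$, and the rescaled interface measures would tend to $0$. This contradicts Theorem \ref{thm:DEGL}(2). So the closure of the interface of $F_\infty$ is non-empty and contains $L$. For a minimizer of the flat energy, this closure is a smooth hypersurface with boundary, with contact angle $\theta$, near $\cH^{n-2}$-a.e.\ one of its points on the wall (\cite{DM1,DM2}; see \cite{CEL} for a stronger estimate). In particular this holds at some point of $L$. A cone that is invariant along $L$ equals its tangent cone at that point. So $V_{F_\infty}$ is a rotation of $V^{(\theta)}$. By Theorem \ref{thm:DEGL}(1), $\overline{\Sigma_F}$ is a smooth capillary hypersurface near $x$.

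Thus $\overline{\Sigma_F}\cap U'$ is an embedded capillary hypersurface $\Sigma$ outside a negligible set $Z$.

\emph{Step 4: stability.} Given $\varphi\in C_c^\infty(\Sigma)$, choose a tangential field $X$, supported in $U'\setminus Z$, whose normal component along $\Sigma$ is $\varphi$. Let $\Phi_t$ be its flow. With all quantities computed in $g_k$, the second variation formula reads
\[
\frac{d^2}{dt^2}\Big|_{t=0}\cA_k(\Phi_t(F))=\int_\Sigma\Big(|\nabla\varphi|^2-\big(|A|^2+\mathrm{Ric}(\nu,\nu)+\del_\nu h_k\big)\varphi^2\Big)+\int_{\del\Sigma}\big(\cot\beta\,A(\eta,\eta)+b\big)\varphi^2.
\]
Here $b$ is bounded in terms of $\beta$, $\nabla\beta$ and the second fundamental form of $\del M$. For constant data this is the formula of \cite{RS}. Variable data add the term $\del_\nu h_k$, and add $(\del_{\bar\nu}\cos\beta)/\sin^2\beta$ to $b$, where $\bar\nu$ is the outer normal of $T_F$ in $\del M$.

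It remains to estimate the penalty, which we do in the metric $g$. We have
\[
\frac d{dt}\Big|_{t=0}\mu_{\Phi_t(F)}(\phi_j)=\int_\Sigma(\del_\nu\phi_j+H\phi_j)\,g(X,\nu)+\int_{\del\Sigma}\phi_j\,g(X,\eta+\cos\beta\,\bar\nu).
\]
Since $g_k$ is conformal to $g$, the contact angle in $g$ is also $\beta$. So $\eta+\cos\beta\,\bar\nu=\sin\beta\,N$, and the boundary term vanishes. By \eqref{eq:small}, the mean curvature in $g$ is bounded independently of $k$. The derivative above, and that of $\int_{\Phi_t(F)}\phi_j$, are therefore at most $C2^{-j}\int_\Sigma|\varphi|$ in absolute value. By dominated convergence,
\[
\lim_{t\to0}t^{-2}\,\bd(\Phi_t(F),F)^2\le C\Big(\int_\Sigma|\varphi|\Big)^2\le C\int_\Sigma\varphi^2,
\]
with $C$ independent of $k$. By \eqref{eq:locmin}, the second variation is at least $-C\lambda_k\int_\Sigma\varphi^2$. Since $\lambda_k\to0$, this gives \eqref{eq:stab} with $\Lambda$ as claimed.
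\end{proof}

\section{Min-max construction}\label{sec:minmax}

In this section we produce a sequence to which Theorem \ref{thm:am} applies. The argument is that of Almgren and Pitts \cite{Pitts}, in the one-parameter form of \cite{CD}. We give the details because Definition \ref{def:am} differs from theirs. Here $B_r(x)$ is the intersection of $M$ with a geodesic ball of $\widetilde M$.

\begin{theorem}\label{thm:minmax}
We have $\max\{\cA(\emptyset),\cA(M)\}<\wid<\infty$. There are $\eps_k,\rho_k\to0$ and sets $E_k\in\cC$ with $\cA(E_k)\to\wid$, $E_k\to\Omega$ in $L^1$ and $\mu_{E_k}\to\mu$, such that:
\begin{enumerate}
\item $\limsup_{r\to0}r^{-n}\mu(B_r(x))<\infty$ for every $x\in M$;
\item for every $x\in M$ and $r\ge\rho_k$, the set $E_k$ is $(\eps_k,\rho_k)$-almost minimizing in at least one of $B_r(x)$ and $M\setminus\overline{B_{6r}(x)}$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Paths and chains]\label{lem:paths}
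Let $\rho>0$ be small.
\begin{enumerate}
\item If a continuous path lies in an open subset $\mathcal O$ of $(\cC,\bd)$, then its endpoints are joined by a $\rho$-chain in $\mathcal O$.
\item The endpoints of a $\rho$-chain with energies at most $a$ are joined by a continuous path with energies at most $a+C_0\rho^n$. Here $C_0$ depends only on $M$ and the data.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\{E_t\}$ be the path, and let $t_i\to t$. The members of the chains from $E_{t_i}$ to $E_t$ in Lemma \ref{lem:interp} converge to $E_t$ in $L^1$, and their energies are at most $\cA(E_t)+o(1)$. By \eqref{eq:lsc} they converge to $E_t$ in $\bd$, so they eventually lie in $\mathcal O$. Since the sequence $t_i$ was arbitrary, $E_s$ is joined to $E_t$ by a $\rho$-chain in $\mathcal O$ for all $s$ near $t$. The claim follows because $[0,1]$ is connected.

(2) Let $E,E'$ be consecutive members. They agree outside a coordinate ball $D_1$ of radius at most $C\rho$. Let $D_s$, $0\le s\le1$, be the concentric ball with $s$ times its radius. Distinct spheres in a chart meet in $\cH^n$-null sets, so only countably many of them are charged by $\mu_E+\mu_{E'}$. We may thus choose the center so that no $\del D_s$ is charged. The inner and outer traces of $\chi_E$ on each $\del D_s$ then agree. Hence
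\[
\mu_{E\setminus D_s}(M)=\mu_E(M\setminus D_s)+\cH^n(E\cap\del D_s)
\]
is continuous in $s$, and it is at most $\mu_E(M)+C\rho^n$. The same holds for $E'$. Follow these two paths from $E$ to $E\setminus D_1=E'\setminus D_1$, and from there to $E'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minmax}]
\emph{Step 1: the width.} Adding small balls one at a time gives a $\rho$-chain from $\emptyset$ to $M$. So $\wid<\infty$ by Lemma \ref{lem:paths}(2).

The divergence theorem for $N$ gives $\cH^n(T_E)\le\cH^n(\Sigma_E)+C|E|$. If $|E|=v$ is small, the relative isoperimetric inequality therefore gives
\[
\min\{\cA(E)-\cA(\emptyset),\ \cA(M\setminus E)-\cA(M)\}\ge(1-\max\cos\beta)\cH^n(\Sigma_E)-Cv\ge cv^{\frac n{n+1}}-Cv>0.
\]
Every sweepout contains sets of volume $v$ and of volume $|M|-v$. This proves the lower bound.

\emph{Step 2: pull-tight.} Choose smooth tangential fields $X_j$ with $\|X_j\|_{C^j}\le2^{-j}$, whose span is $C^1$-dense in the tangential fields. For $\cA(E)\le\wid+1$ put
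\[
s(E)^2=\sum_j\delta\cA_E(X_j)^2,\qquad X_E=-\sum_j\delta\cA_E(X_j)\,X_j.
\]
Then $\|X_E\|_{C^2}\le Cs(E)\le C$ and $\delta\cA_E(X_E)=-s(E)^2$. Let $\Psi(E)$ be the image of $E$ under the flow of $X_E$ at a fixed small time $t_0$. By Taylor's formula,
\begin{equation}\label{eq:tight}
\cA(\Psi(E))\le\cA(E)-t_0s(E)^2+Ct_0^2s(E)^2\le\cA(E)-\tfrac12t_0s(E)^2.
\end{equation}
By Reshetnyak's theorem, $X_E$ and $\Psi(E)$ depend continuously on $E\in(\cC,\bd)$. Also $\Psi$ fixes $\emptyset$ and $M$. So $\Psi$ maps sweepouts with energies at most $\wid+1$ to sweepouts.

\emph{Step 3: the combinatorial argument.} Let $\eps\in(0,1)$ satisfy $3\eps<\wid-\max\{\cA(\emptyset),\cA(M)\}$. Choose a small $\rho<\eps$ with $C_0\rho^n<\eps$. Write $F\sim F'$ if $F$ and $F'$ are joined by a $\rho$-chain with energies less than $\wid-\eps$. By Lemma \ref{lem:paths}(2), $\emptyset\not\sim M$.

Take a sweepout $\{E_t\}$ with energies less than $\wid+\eps$. By Lemma \ref{lem:paths}(1), there is a $\rho$-chain $\emptyset=F_0,\dots,F_l=M$ with energies less than $\wid+\eps$ such that, for each $i$, there is a $t$ with
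\begin{equation}\label{eq:near}
\bd(F_i,\Psi(E_t))+|\cA(F_i)-\cA(\Psi(E_t))|<\eps.
\end{equation}
Call $F_i$ \emph{high} if $\cA(F_i)\ge\wid-2\eps$, and \emph{low} otherwise. We claim that some high $F_i$ has property (2) of the theorem, with parameters $(\eps,\rho)$.

Suppose not. Then every high $F_i$ has descents in both sets of a pair $B_{r_i}(x_i)$, $M\setminus\overline{B_{6r_i}(x_i)}$, where $r_i\ge\rho$. Fix such descents. Write $F^U$ for the endpoint of a descent of $F$ in $U$. We use three observations.
\begin{enumerate}
\item[(i)] If $F_i$ is low and has a descent in $U$, then $F_i\sim F_i^U$, by the descent itself.
\item[(ii)] If $F_i$ has descents in disjoint open sets $U$ and $U'$, then $F_i^U\sim F_i^{U'}$. Indeed, start from $F_i^U$, perform the descent in $U'$, and then undo the descent in $U$. The energy changes in $U$ and $U'$ add, so all energies are less than $(\wid+\eps)-3\eps+\eps=\wid-\eps$.
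\item[(iii)] Suppose that $|i-j|=1$ and that $F_i$ and $F_j$ agree outside a compact set disjoint from $U$. Then the modifications that form a descent of $F_i$ in $U$ also form a descent of $F_j$, and $F_i^U\sim F_j^U$ in one step.
\end{enumerate}
Assign a $\sim$-class to each $i$. If $F_i$ is low, take the class of $F_i$. If $F_i$ is high, take the common class of the endpoints of its two descents, which exists by (ii).

Consecutive indices receive the same class. This is clear if both sets are low. Otherwise let $S$ be a compact set of diameter at most $\rho$ outside which the two sets agree. If exactly one of them is high, then $S$ misses one member of its pair, and we apply (iii) and (i).

Suppose that $F_i$ and $F_j$ are both high, with $r_j\le r_i$. If $\operatorname{dist}(x_i,x_j)>3r_i$, then $B_{r_j}(x_j)$ is at distance greater than $\rho$ from $B_{r_i}(x_i)$. If not, it is at distance greater than $\rho$ from $M\setminus\overline{B_{6r_i}(x_i)}$. In either case we have two disjoint open sets, one from each pair, and $S$ misses at least one of them. Transfer the descent in that set by (iii), and apply (ii).

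Since $F_0$ and $F_l$ are low, we get $\emptyset\sim M$. This contradiction proves the claim.

\emph{Step 4: conclusion.} Apply Step 3 with $\eps=\eps_k\to0$. Let $E_k$ be the resulting sets, and pass to a convergent subsequence. Then $\cA(E_k)\to\wid$ and (2) holds.

Let $E_k'$ be the slices $E_t$ that correspond to $E_k$ in \eqref{eq:near}. Then $\cA(\Psi(E_k'))\to\wid$ and $\cA(E_k')<\wid+\eps_k$, so $s(E_k')\to0$ by \eqref{eq:tight}. Hence $X_{E_k'}\to0$ in $C^2$ and $\mu_{E_k'}\to\mu$. Also $\delta\cA_{E_k'}(X)\to0$ for every tangential $X$. By \eqref{eq:deltaV}, any subsequential limit $V$ of $V_{E_k'}$ is a varifold with weight $\mu$ such that $|\delta V(X)|\le C\int|X|\,d\mu$ for tangential $X$. The interior and boundary monotonicity formulas, which do not require rectifiability, give (1).
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
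By Remark \ref{rem:swap} we may assume $\beta<\pi/2$. Take $E_k$, $\Omega$ and $\mu$ from Theorem \ref{thm:minmax}. We show that there is a configuration $(W,T)$ in $M$ that satisfies \eqref{eq:ident} and \eqref{eq:dim}.

Suppose first that every point of $M$ has a neighborhood in which infinitely many $E_k$ are $(\eps_k,\rho_k)$-almost minimizing. Theorem \ref{thm:am} gives a configuration in each of these neighborhoods. By uniqueness they agree on overlaps, and so they define the required configuration in $M$.

Otherwise there is a point $p$ such that, for every $r>0$, the set $E_k$ has a descent in $B_r(p)$ for all large $k$. By Theorem \ref{thm:minmax}(2), $E_k$ is then almost minimizing in $M\setminus\overline{B_{6r}(p)}$ for large $k$. Theorem \ref{thm:am} gives a $\Lambda$-stable configuration $(W,T)$ in $M\setminus\{p\}$ that satisfies \eqref{eq:ident} and \eqref{eq:dim} there.

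By Theorem \ref{thm:minmax}(1), $\mu(B_r(p))=O(r^n)=o(r)$. A cutoff at $p$ therefore extends \eqref{eq:stat} and \eqref{eq:ident} to $M$. The singular set remains negligible when $p$ is added to it; for $n=2$ it was empty. So $(W,T)$ is a $\Lambda$-stable configuration in $M$. Theorem \ref{thm:compact}, applied to the constant sequence, gives \eqref{eq:dim} in all of $M$.

In both cases $\wid=\lim\cA(E_k)=\mu(M)-\int_\Omega h$. With \eqref{eq:ident}, this is the last assertion of the theorem. Finally, suppose that $\Sigma$ were empty. Since $M$ is connected, \eqref{eq:ident} would give $(\Omega,T)=(\emptyset,\emptyset)$ or $(\Omega,T)=(M,\del M)$. Then $\wid$ would equal $\cA(\emptyset)$ or $\cA(M)$, contrary to Theorem \ref{thm:minmax}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:euclid}]
Apply Theorem \ref{thm:main} with $h=0$. If $\del\Sigma$ were empty, the cutoffs would show that $|W|$ is a non-zero stationary varifold in $\R^{n+1}$ with compact support. Testing with the position vector shows that this is impossible.

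At a double point in $\mathring M$, write the two sheets as graphs over their common tangent plane, and let $v$ be the difference of the two functions. Since $h=0$, $v$ solves a linear elliptic equation. By Definition \ref{def:cap}, $Dv=0$ wherever $v=0$. If $v$ did not vanish identically near the point, some ball in $\{v\ne0\}$ would touch $\{v=0\}$, contradicting the Hopf lemma. So the two sheets have the same image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:teaser}]
By the second variation formula in the proof of Lemma \ref{lem:reg}, the interfaces and wet regions of the $E_k$ are $\Lambda$-stable configurations for a fixed $\Lambda$. Apply Theorem \ref{thm:compact}.
\end{proof}

\section{Appendix: stable cones of low dimension}\label{sec:app}

The following argument is known, see \cite{CEL}. We include it so that Theorem \ref{thm:main}, with smoothness for $n\le3$, does not depend on \eqref{eq:ntheta}.

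\begin{lemma}
For every $\theta\in(0,\pi)$ we have $n_\theta\ge4$.
\end{lemma}

\begin{proof}
The link of a $2$-dimensional minimal cone is a geodesic, so the cone is flat.

Let $\Gamma\subset S^3$ be the link of a stable $3$-dimensional cone. Test \eqref{eq:stab}, with $\Lambda=0$, against radial functions. The sharp constant in Hardy's inequality gives
\[
\int_\Gamma|A|^2-\cot\theta\int_{\del\Gamma}A(\eta,\eta)\le\tfrac14\cH^2(\Gamma).
\]
Differentiating \eqref{eq:N} along $\del\Gamma$ shows that $\eta$ is a principal direction, and that $\del\Gamma$ has geodesic curvature $\cot\theta\,A(\eta,\eta)$. The Gauss curvature of $\Gamma$ is $1-\frac12|A|^2$. By the Gauss--Bonnet theorem,
\[
2\pi\chi(\Gamma)=\cH^2(\Gamma)-\tfrac12\int_\Gamma|A|^2+\cot\theta\int_{\del\Gamma}A(\eta,\eta)\ge\tfrac34\cH^2(\Gamma)>0.
\]
Since $\Gamma$ is orientable, it is a disc or a sphere. Its Hopf differential is holomorphic, and it is real along $\del\Gamma$ because $\eta$ is a principal direction. So it vanishes, and $A=0$.
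\end{proof}

\end{document}
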